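\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\a}{\alpha}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\tD}{\widetilde D}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\setcounter{tocdepth}{1}

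\title[Sharp regularity in big cohomology classes]{Sharp regularity for Monge-Amp\`ere equations in big cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\a$ be a big class on a compact K\"ahler manifold, and let $T\in\a$ be a positive current of full mass with $\langle T^n\rangle=F\,dV$. Suppose that $F$ is smooth and positive outside an analytic subset $Z$. We prove that $T$ is smooth on $\Amp(\a)\setminus Z$ if $F$ is bounded by a negative power of the distance to $Z$ plus a function in the Orlicz class $L\exp H(\log L)$, where $\int^\infty H(s)s^{-2}ds=\infty$. No control on the derivatives of $F$ near $Z$ is needed, and continuous or H\"older densities give $C^{1,\gamma}$ or $C^{2,\beta}$ potentials. The condition on $H$ is optimal: whenever the integral converges there is a counterexample in a K\"ahler class on $\PP^1\times\PP^1$. The proof rests on a complex version of Pogorelov's interior regularity theorem, which holds under an optimal condition on the modulus of continuity.
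\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$, with a smooth volume form $dV$, and let $\theta$ be a smooth representative of a big class $\a\in H^{1,1}(X,\R)$. Boucksom, Eyssidieux, Guedj and Zeriahi \cite{BEGZ} proved that for every density $F\ge0$ of total mass $\vol(\a)$ the equation
\begin{equation}\label{equ:MA}
\MA(\f):=\langle(\theta+dd^c\f)^n\rangle=F\,dV
\end{equation}
has a $\theta$-psh solution $\f$, unique up to a constant. They showed that $\f$ is smooth on the ample locus $\Amp(\a)$ if $F$ is smooth and positive and $\a$ is nef.

The nefness assumption was recently removed by Guyett and Mc~Gowan \cite{GM}. Their theorem allows densities $F\in L^p$, $p>1$, which degenerate along an analytic set $Z$, provided that either $\Delta\log F$ has a polynomial lower bound near $Z$, or $\log F$ is a difference of quasi-psh functions. Conditions of this kind on the second derivatives of $F$ are also used in the K\"ahler case \cite{DL}. Whether smoothness of $F$ outside a divisor already implies smoothness of $\f$ there is one of the problems recorded in \cite{DGZ}.

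\smallskip

We show that the answer depends on the size of $F$, and we find the exact threshold. By a \emph{gauge} we mean an increasing homeomorphism $H$ of $[0,\infty)$ such that $c\sqrt s\le H(s)\le s$ for some $c>0$ and all large $s$. It is \emph{divergent} if
$$\int_1^\infty\frac{H(s)}{s^2}\,ds=+\infty,$$
and \emph{convergent} otherwise. We let $L_H$ be the set of measurable functions $g\ge0$ on $X$ with $\int_Xg\,e^{H(\log^+g)}dV<\infty$. Linear gauges give the spaces $L^p$, $1<p\le2$. A gauge equal to $s/(\log s)^a$ for large $s$ is divergent if and only if $a\le1$.

Fix a quasi-psh function $\chi$ whose polar set $Z:=\{\chi=-\infty\}$ is closed and which is locally bounded outside $Z$, and set
$$\Omega:=\Amp(\a)\setminus Z.$$
For instance $Z$ may be any proper analytic subset, with $e^{-\chi}\ge\dist(\cdot,Z)^{-N}$ for any given $N$. We consider densities such that
\begin{equation}\label{equ:growth}
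F\le C\,(e^{-\chi}+g)\qquad\text{for some }g\in L_H\text{ and }C>0.
\end{equation}

\begin{thmA}
Let $\f$ be a solution of \eqref{equ:MA} with full Monge-Amp\`ere mass, and assume that \eqref{equ:growth} holds for a divergent gauge $H$.
\begin{itemize}
\item[(i)] If $F$ is continuous and positive on $\Omega$, then $\f\in C^{1,\gamma}_{\rm loc}(\Omega)$ for all $\gamma<1$.
\item[(ii)] If moreover $F\in C^{\beta}_{\rm loc}(\Omega)$ with $0<\beta<1$, then $\f\in C^{2,\beta}_{\rm loc}(\Omega)$.
\item[(iii)] If moreover $F$ is smooth on $\Omega$, then $\theta+dd^c\f$ is a K\"ahler form on $\Omega$.
\end{itemize}
\end{thmA}

In particular the main theorem of \cite{GM} holds without either of its hypotheses on the derivatives of $F$. As far as we know, (iii) is new even when $\a$ is K\"ahler and $F$ is bounded.

\smallskip

Theorem A is deduced from a local statement. For $u$ psh on an open subset of $\C^n$ we write $u''=(u_{j\bar k})$, and we understand the equation $\det u''=F$ in the sense of Bedford and Taylor. We say that $u$ is \emph{$H$-continuous} if, locally,
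$$|u(x)-u(y)|\le C\exp\big(-H(\log|x-y|^{-1})\big).$$
Linear gauges correspond to H\"older continuity. We denote by $\Sing(u)$ the complement of the largest open set on which $u$ is $C^{1,\gamma}_{\rm loc}$ for all $\gamma<1$. If $F$ is smooth and positive, this is the singular support of $u$ (see Theorem~\ref{thm:LLZ}).

\begin{thmB}
Let $u$ be a psh function on an open set $V\subset\C^n$ such that $\det u''=F$ is continuous and positive. Assume that $u$ is $H$-continuous for a divergent gauge $H$. Then for every psh function $\p$ on $V$ and every open set $G\Subset V$,
$$\inf_{\Sing(u)\cap\overline G}(u-\p)=\inf_{\Sing(u)\cap\partial G}(u-\p).$$
In particular, if $u\ge\p$ on $\partial G$, then $G\cap\{u<\p\}$ does not meet $\Sing(u)$.
\end{thmB}

Thus a H\"older continuous solution with smooth positive density is smooth on its relatively compact sublevel sets. For the real equation the corresponding results are due to Pogorelov and Caffarelli \cite{Pog,Caf}, and they need no assumption on the modulus of continuity. In the complex case the assumption cannot be weakened.

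\begin{thmC}
Let $H$ be a convergent gauge.
\begin{itemize}
\item[(i)] Let $\omega$ be the product Fubini-Study form on $\PP^1\times\PP^1$. There is a density $f\in L_H$, smooth and positive outside two points, such that the solution of $(\omega+dd^c\f)^2=f\omega^2$ is continuous, but is not H\"older continuous near any point of a holomorphic disc which avoids these two points.
\item[(ii)] There is an $H$-continuous psh exhaustion function $u$ on $\C^2$ such that $\det u''$ is smooth and positive, and $u$ is not locally H\"older continuous.
\end{itemize}
\end{thmC}

By (i), the problem mentioned above has a negative answer in general, even for densities which lie in $L(\log L)^N$ for all $N$. By (ii), the Dirichlet problem with zero boundary values on a bounded hyperconvex domain may have a singular solution when the density is smooth and positive up to the boundary. This problem is also discussed in \cite{DGZ}; we do not settle its special case of constant density.

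\smallskip

Our results extend to the equations $\MA(\f)=e^{\lambda\f}f\,dV$ for either sign of $\lambda$, which gives the following.

\begin{thmD}
Let $\Delta$ be an $\R$-divisor on $X$ with simple normal crossing support and coefficients at most $1$. Assume that $\a=\pm c_1(K_X+\Delta)$ is big. Then every K\"ahler-Einstein current of $(X,\Delta)$ with full Monge-Amp\`ere mass is a K\"ahler form on $\Amp(\a)\setminus\operatorname{Supp}\Delta$.
\end{thmD}

To prove Theorem B we compare $u$ with its averages on small balls. We use the Green averages of Hu and Sheng \cite{HS}, and the idea of Deng, Hu, Huang, Liu, Sheng and Zhang \cite{DHHLSZ} of combining two radii at a contact point. The main new point is to let the radii depend exponentially on $u-\p$, at a rate which grows as the scale shrinks. Each change of scale then carries regularity across a thin layer of level sets of $u-\p$, and the widths of these layers have an infinite sum precisely when $H$ is divergent. Further comparisons with earlier work are made in Section~\ref{sec:compare}.

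\section{Preliminaries}

We use the notation of \cite{BEGZ}, with $dd^c=\frac i{2\pi}\partial\bar\partial$. Constants $C_n$ depend only on $n$, and $C$, $c$ may change from line to line.

\subsection{Gauges}
Let $H$ be a gauge and $L:=H^{-1}$. Then $L(\ell)\le C\ell^2$ for large $\ell$, and $H$-continuous functions are Dini continuous.

\begin{lem}\label{lem:gauge}
Let $\ell_k=q^k\ell_0$ with $q>1$ and $\ell_0>0$. Then $H$ is divergent if and only if $\sum_k\ell_k/L(\ell_k)=\infty$.
\end{lem}

\begin{proof}
Since $L$ is increasing, the series converges if and only if $\int_{\ell_0}^\infty d\ell/L(\ell)$ does. By Fubini's theorem this integral equals $\int_0^\infty(H(s)-\ell_0)_+\,s^{-2}ds$.
\end{proof}

\subsection{Weak solutions}
Until the end of Section~\ref{sec:local}, $u$ is an $H$-continuous psh function on $V\subset\C^n$, and $\det u''=F$ is continuous and positive. We use two standard facts.
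\begin{itemize}
\item[(a)] If $u_\eta$ is a mollification of $u$ at scale $\eta$, then $\det u_\eta''(z)\ge\inf_{B(z,\eta)}F$. This follows by convolution from the mixed Monge-Amp\`ere inequality \cite{Din} for $dd^cu$ and constant positive forms.
\item[(b)] If a $C^2$ function $v$ touches $u$ from below at $z_0$ and $v''(z_0)>0$, then $\det v''(z_0)\le F(z_0)$. This follows from the comparison principle \cite{BT} on a small ball.
\end{itemize}
Higher regularity will come from the following theorem of Li, Li and Zhang.

\begin{thm}[\cite{LLZ}]\label{thm:LLZ}
Let $0<\beta<1$. There is $\gamma_0=\gamma_0(n,\beta)<1$ such that if $F$ is positive and $C^\beta_{\rm loc}$, and $u\in C^{1,\gamma}_{\rm loc}$ for some $\gamma\in(\gamma_0,1)$, then $u\in C^{2,\beta}_{\rm loc}$.
\end{thm}

The equation is then locally uniformly elliptic, and Schauder theory shows that $u$ is smooth if $F$ is.

\subsection{Green averages}
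Let $\cB_tu(z)$ and $\cS_tu(z)$ be the averages of $u$ on the ball and on the sphere of center $z$ and radius $t$. Following \cite{HS}, we set
$$U(z,t):=\frac2{t^2}\int_0^ts\,\cB_su(z)\,ds=\int u(z+t\xi)\rho(\xi)\,d\xi,\qquad D(z,t):=U(z,t)-u(z).$$
The radial probability density $\rho$ is a multiple of the Green function of the unit ball with pole at $0$. The function $D$ is nonnegative and nondecreasing in $t$. Jensen's formula and the monotonicity of $\cS_tu$ give
\begin{equation}\label{equ:green}
D(z,t)\le\cS_tu(z)-u(z)=\frac{t^2}n\tr U''(z,t)\le C_nD(z,2t),
\end{equation}
where $U''$ is the complex Hessian in $z$.

The middle equality holds at first in the sense of distributions. It shows that $\Delta_zU$ is Dini continuous, locally uniformly in $t>0$. Hence $U$ is $C^2$ in $z$, with derivatives which are continuous in $(z,t)$. Since $t\,\partial_tU=2(\cB_tu-U)$ is $C^1$, we see that \emph{$U$ is a $C^2$ function of $(z,t)$}. As $\nabla\rho$ is integrable, we also have
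\begin{equation}\label{equ:grad}
t|\nabla_zU|+t\,\partial_tU\le C_n\varpi(t)
\end{equation}
for any modulus of continuity $\varpi$ of $u$.

If $0<\gamma<1$ and $D(z,t)\le Ct^{1+\gamma}$ for $z$ in an open set and all small $t$, then $u$ is $C^{1,\gamma}_{\rm loc}$ on this set. Indeed, Jensen's formula and \eqref{equ:green} give $\Delta u(B(z,t))\le Ct^{2n-1+\gamma}$, and the Newtonian potential of such a measure is $C^{1,\gamma}$ (see for instance the appendix of \cite{DHHLSZ}).

\begin{lem}\label{lem:radius}
Let $\tau(z)=t+q\cdot(z-z_0)$, with $t>0$, $q\in\C^n$ and $|q|\le1/2$. The complex Hessian $M$ of $z\mapsto U(z,|\tau(z)|)$ at $z_0$ is positive and satisfies
$$\det M\ge\inf_{B(z_0,t)}F,\qquad\tfrac14\tr U''(z_0,t)\le\tr M\le\tfrac94\tr U''(z_0,t).$$
\end{lem}

\begin{proof}
We have $U(z,|\tau(z)|)=\int u(z+\tau(z)\xi)\rho(\xi)d\xi$. The affine map $z\mapsto z+\tau(z)\xi$ has determinant $1+q\cdot\xi$ and singular values in $[1/2,3/2]$. If $u$ is smooth, the trace inequalities follow. The determinant inequality follows from the concavity of $\log\det$, because $\int\log|1+q\cdot\xi|^2\rho(\xi)d\xi=0$. In general we apply this to the mollifications of $u$ and use (a). Their Green averages are the mollifications of $U$, so they converge in $C^2$.
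\end{proof}

\section{A minimum principle on the singular set}\label{sec:local}

In this section the centers of all balls lie in a fixed compact subset of $V$, and all radii are small. We fix a smooth psh function $\p$ near this compact set and put $w:=u-\p$. We let $\varpi(t)=Ce^{-H(\log1/t)}\ge t$ be a modulus of continuity for both $u$ and $w$ near it. Points outside $\Sing(u)$ are called \emph{regular}.

\subsection{A two-scale inequality}
Given $T\ge4$, we write
$$R:=T/2,\qquad\e:=R^{-2},\qquad\tD(z,t):=D(z,t)+\e D(z,Rt).$$
For $A=0$ the next lemma is a variant of the contact argument of \cite{DHHLSZ}.

\begin{lem}\label{lem:contact}
For each $\kappa\in(0,1/n]$ there are $T\ge4$ and $c>0$ with the following property. Let $\d>0$, $p\in\C^n$, and $A,K\ge0$ with $AK=0$. Suppose that
$$z\mapsto\tD\big(z,\d e^{-Aw(z)}\big)-K|z-p|^2$$
has a local maximum at $z_0$, and set $t_0:=\d e^{-Aw(z_0)}$. If
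$$t_0\le c,\qquad A\varpi(Tt_0)\le c,\qquad K\left(\frac{D(z_0,Tt_0)}{(Tt_0)^2}\right)^{n-1}\le c,$$
then $\tD(z_0,t_0)\le T^{\kappa-2}D(z_0,Tt_0)$.
\end{lem}

\begin{proof}
We allow $c$ to depend on $T$, and we choose $T$ at the end. Let $m$ be the maximal value and $\widetilde U(z,t):=U(z,t)+\e U(z,Rt)$. The $C^2$ function
$$(z,y)\mapsto\widetilde U\big(z,\d e^{-A(y-\p(z))}\big)-(1+\e)y-K|z-p|^2-m$$
has negative derivative in $y$. It vanishes at $(z_0,u(z_0))$ and is nonpositive at $(z,u(z))$ for $z$ near $z_0$. Its zero set is therefore the graph of a $C^2$ function $v$ which touches $u$ from below at $z_0$. With $t(z):=\d e^{-A(v-\p)(z)}$ we have
\begin{equation}\label{equ:implicit}
\widetilde U(z,t(z))=(1+\e)v(z)+K|z-p|^2+m.
\end{equation}
Put $a:=At_0\,\partial_t\widetilde U(z_0,t_0)$ and $q:=-2At_0\,\partial(v-\p)(z_0)$. If $A=0$ both vanish. Otherwise $K=0$, and differentiating \eqref{equ:implicit} gives
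$$(1+\e+a)\,\partial(v-\p)=\partial_z\widetilde U-(1+\e)\partial\p\quad\text{at }z_0.$$
By \eqref{equ:grad} we get $a+|q|\le CA\varpi(Tt_0)$. For $c$ small we thus have $0\le a\le\e$ and $R|q|\le1/2$.

Let $\tau(z):=t_0+q\cdot(z-z_0)$, and let $M_1$, $M_2$ be the complex Hessians at $z_0$ of $U(z,|\tau(z)|)$ and $U(z,R|\tau(z)|)$. The function $\log|\tau|$ is pluriharmonic and has the same $1$-jet at $z_0$ as $\log t(z)$. By the chain rule, the complex Hessian of the left-hand side of \eqref{equ:implicit} at $z_0$ is therefore $M_1+\e M_2-a(v-\p)''$. Hence
\begin{equation}\label{equ:hess}
(1+\e+a)\,v''(z_0)=M_1+\e M_2+a\p''(z_0)-KI.
\end{equation}
Lemma~\ref{lem:radius}, \eqref{equ:green} and the uniform continuity of $\log F$ give, for $c$ small,
\begin{equation}\label{equ:M}
\det M_j\ge e^{-\e}F(z_0)\quad(j=1,2),\qquad\tr M_2\le C_n\frac{D(z_0,Tt_0)}{(Tt_0)^2}.
\end{equation}
The smallest eigenvalue of $M_2$ is at least $\det M_2/(\tr M_2)^{n-1}$, so the assumption on $K$ yields $KI\le\frac\e2M_2$ for $c$ small. Since $\p''\ge0$, it follows from \eqref{equ:hess} and (b) that
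$$\det\big(M_1+\tfrac\e2M_2\big)\le e^{2n\e}F(z_0).$$
Together with \eqref{equ:M}, this shows that the eigenvalues $\lambda_j>0$ of $M_1^{-1}M_2$ satisfy
$$\prod_j\big(1+\tfrac\e2\lambda_j\big)\le e^{(2n+1)\e},\qquad\prod_j\lambda_j\ge e^{-(2n+1)\e}.$$
The first inequality gives $\lambda_j\le C_n$, and the second then gives $\lambda_j\ge1/C_n$. Thus $M_1\le C_nM_2$. Using \eqref{equ:green}, Lemma~\ref{lem:radius} and \eqref{equ:M}, we obtain
$$D(z_0,t_0)\le\frac{4t_0^2}n\tr M_1\le C_nT^{-2}D(z_0,Tt_0).$$
The term $\e D(z_0,Rt_0)$ satisfies the same bound. Since $C_n$ does not depend on $T$, it remains to take $T^\kappa$ large enough.
\end{proof}

\subsection{Passing to smaller scales}

\begin{lem}\label{lem:refine}
Let $\kappa$ and $T$ be as in Lemma~\ref{lem:contact}. There is $h_0>0$ such that if $h\le h_0$ and $D(\cdot,h)\le h^{2-1/n}$ on $B(p,h^{1/3})$, then
$$D(p,t)\le T^2h^{\kappa-1/n}\,t^{2-\kappa}\qquad\text{for all }0<t\le h.$$
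\end{lem}

\begin{proof}
Set $h_j:=hT^{-j}$ and $m_j:=h^{\kappa-1/n}h_j^{2-\kappa}\le h_j^{2-1/n}$. Suppose that $D(\cdot,h_j)\le m_j$ on the closed ball of center $x$ and radius $2(h_j/c)^{1/2}$. The function
$$z\mapsto\tD(z,h_{j+1})-c\,h_j^{1-1/n}|z-x|^2$$
is nonnegative at $x$, and at most $2m_j-4h_j^{2-1/n}<0$ on the boundary of this ball. It thus has an interior maximum point $z_0$. Lemma~\ref{lem:contact} applies with $A=0$ and gives
$$D(x,h_{j+1})\le\tD(z_0,h_{j+1})\le T^{\kappa-2}m_j=m_{j+1}.$$
For small $h$ we have $\sum_j2(h_j/c)^{1/2}<h^{1/3}$, so that $D(p,h_j)\le m_j$ for all $j$ by induction. We conclude by the monotonicity of $D$ in $t$.
\end{proof}

Since $\kappa$ is arbitrarily small, we get:

\begin{cor}\label{cor:regular}
If $D(z,t)\le t^{2-1/n}$ for all $z$ near $x$ and all small $t$, then $x$ is regular.
\end{cor}

\subsection{Proof of Theorem B}

\begin{pro}\label{pro:climb}
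Assume that $H$ is divergent. Let $G\Subset V$ be open, with $\p$ smooth and psh near $\overline G$, and let $b\in\R$. If all points of $\partial G\cap\{w\le b\}$ are regular, then so are all points of $G\cap\{w<b\}$.
\end{pro}

\begin{proof}
Fix $b'<b$. Set $\kappa:=1/(5n)$ and $N:=10n$, and let $T$ be given by Lemma~\ref{lem:contact}. Let $K_0$ be a compact neighborhood of $\partial G\cap\{w\le b\}$ consisting of regular points. For small $r$, we have $D(z,t)\le t^{2-2\kappa}$ for $z\in K_0$ and $t\le r$, and $K_0$ contains all $z\in\overline G$ such that $w(z)\le b$ and $\dist(z,\partial G)\le r$. Consider the property
$$P(s,r):\quad D(z,t)\le t^{2-2\kappa}\ \text{ for all }t\le r\text{ and all }z\in\overline G\text{ with }w(z)\le\min(s,b).$$
Let $r$ be an integer power of $1/T$, and put
$$\ell:=\log\frac1r,\qquad A:=\frac{L(3N\ell)}{b-b'},\qquad\sigma:=\frac\ell A.$$
Since $A\le C\ell^2$ and $\varpi(r)\le Ce^{-c\sqrt\ell}$, we have $A\varpi(r)\to0$ and $\varpi(r)/\sigma\to0$ as $r\to0$. We claim that for $r$ small, uniformly in $s\le b'$,
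\begin{equation}\label{equ:step}
P(s,r)\ \Longrightarrow\ P(s+\sigma,r^{6N}).
\end{equation}

\smallskip\noindent{\bf Step 1}. We first obtain an estimate at one scale. Assume $P(s,r)$. We may suppose that $\Sigma:=\overline G\cap\{w\ge s\}$ is nonempty, and we set
$$\Theta(\d):=\max_{z\in\Sigma}\tD\big(z,\d e^{-A(w(z)-s)}\big).$$
Let $\d\le r/T$ and let $z_0$ be a maximum point. There are three cases.
\begin{itemize}
\item If $w(z_0)=s$, or if $z_0\in\partial G$ and $w(z_0)\le b$, then $\Theta(\d)\le2\d^{2-2\kappa}$.
\item If $z_0\in\partial G$ and $w(z_0)>b$, then $\Theta(\d)\le2\varpi(e^{-A(b-b')})=Cr^{3N}\le r^{2N}$.
\item Otherwise $z_0$ is interior to $\Sigma$, and Lemma~\ref{lem:contact} with $K=0$ gives $\Theta(\d)\le T^{\kappa-2}\Theta(T\d)$.
\end{itemize}
As $\Theta(r)\le1$, induction on $j$ shows that for $\d=rT^{-j}$,
$$\Theta(\d)\le\max\big\{2\d^{2-2\kappa},\ r^{2N},\ (\d/r)^{2-\kappa}\big\}.$$
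Since $N\kappa=2$, the choice $\d=r^N$ yields $\Theta(r^N)\le2r^{2N-4}$. Set $h:=r^Ne^{-2A\sigma}=r^{N+2}$, so that $h^{2-1/n}=r^{2N-6-2/n}$. Using $P(s,r)$ at the points where $w\le s$, we get
\begin{equation}\label{equ:onescale}
D(\cdot,h)\le h^{2-1/n}\quad\text{on }\overline G\cap\{w\le s+2\sigma\}.
\end{equation}

\smallskip\noindent{\bf Step 2}. Let $p\in\overline G\setminus K_0$ satisfy $w(p)\le\min(s+\sigma,b)$. Since $h^{1/3}\le r$ and $\varpi(r)\le\sigma$, the ball $B(p,h^{1/3})$ lies in $G\cap\{w\le s+2\sigma\}$. By \eqref{equ:onescale} and Lemma~\ref{lem:refine},
$$D(p,t)\le T^2h^{-4\kappa}t^{2-\kappa}\le t^{2-2\kappa}\qquad\text{for }t\le h^5.$$
As $h^5\ge r^{6N}$, this proves \eqref{equ:step}.

\smallskip\noindent{\bf Step 3}. The property $P(s,r)$ holds trivially for $s<\min_{\overline G}w$. Start from such a level and apply \eqref{equ:step} repeatedly. At the $k$-th step we have $\ell_k=(6N)^k\ell_0$, and the level increases by $(b-b')\ell_k/L(3N\ell_k)$. These increments have an infinite sum by Lemma~\ref{lem:gauge}. After finitely many steps we thus obtain $P(s,r)$ with $s>b'$ and $r>0$. By Corollary~\ref{cor:regular}, all points of $G\cap\{w<b'\}$ are regular. Since $b'<b$ was arbitrary, the proposition follows.
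\end{proof}

\begin{proof}[Proof of Theorem B]
Now let $\p$ be an arbitrary psh function. If the statement fails, there are $x\in\Sing(u)\cap G$ and $b\in\R$ such that $(u-\p)(x)<b$ and $u-\p>b$ on the compact set $\Sing(u)\cap\partial G$. Let $\p_j$ be smooth psh functions decreasing to $\p$ near $\overline G$. For large $j$ we have $u-\p_j>b$ on $\Sing(u)\cap\partial G$ by compactness, while $(u-\p_j)(x)<b$. This contradicts Proposition~\ref{pro:climb}.
\end{proof}

\section{Modulus of continuity in big classes}

We return to the global setting. By \cite{Bou} there is a $\theta$-psh function $\p_0\le0$ with analytic singularities whose polar set is $X\setminus\Amp(\a)$, and a K\"ahler form $\omega$ such that $\theta+dd^c\p_0\ge3\omega$. We may take $dV=\omega^n$, and we write $|E|$ for the volume of a set $E$. Let $V_\theta$ be the largest nonpositive $\theta$-psh function. Throughout this section $\f\le0$ has full Monge-Amp\`ere mass and $\MA(\f)=F\,dV$.

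\begin{thm}\label{thm:modulus}
Assume that \eqref{equ:growth} holds for an arbitrary gauge $H$, and set $H_1(s):=H(s/9)/(4n+4)$. Then $\f$ is $H_1$-continuous in every coordinate chart of $\Omega$. Moreover there is a quasi-psh function $\p$, locally bounded on $\Omega$, such that $\theta+dd^c\p\ge2\omega$ and the sublevel sets of $\f-\p$ in $\Omega$ are compact.
\end{thm}

The proof combines the lower bounds of Di~Nezza and Lu \cite{DL} with the Kiselman-Legendre transform, which was used for H\"older estimates in \cite{DDGHKZ}.

\subsection{Two consequences of the comparison principle}
Since $\f$ has full mass, \cite[Corollary 2.3]{BEGZ} states that for every $\theta$-psh function $\Psi$,
\begin{equation}\label{equ:comp}
\int_{\{\f<\Psi\}}\MA(\Psi)\le\int_{\{\f<\Psi\}}\MA(\f).
\end{equation}
The first lemma is close to results of \cite{DDL}.

\begin{lem}\label{lem:exp}
For every $q>0$, the function $e^{q(V_\theta-\f)}$ is integrable.
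\end{lem}

\begin{proof}
Let $K\subset\{\f<V_\theta-t\}$ be compact and non-pluripolar. Let $V_K\ge V_\theta$ be its regularized extremal function and $M:=\sup_XV_K$. By \cite[\S4.1]{BEGZ}, the measure $\MA(V_K)$ has mass $\vol(\a)$ and is carried by $K$, and $|K|\le Ce^{-M/C}$ with $C$ independent of $K$. Put
$$\e:=\min\{1,t/(2M)\},\qquad\Psi:=(1-\e)V_\theta+\e(V_K-M)-t/2.$$
Then $V_\theta-t\le\Psi\le V_\theta-t/2$, so \eqref{equ:comp} gives
$$\e^n\vol(\a)\le\int_K\MA(\Psi)\le\int_{\{\f<V_\theta-t/2\}}F\,dV.$$
The last term tends to $0$ as $t\to\infty$. Hence $M/t\to\infty$ uniformly in $K$, and $|\{\f<V_\theta-t\}|=O(e^{-qt})$ for every $q$.
\end{proof}

Set $Y(x):=x\log^{n+1}(e+x)$. We recall Ko\l odziej's theorem \cite{Kol}: if $f\ge0$, $\int_Xf\,dV=|X|$ and $\int_XY(f)dV\le C'$, then there is an $\omega$-psh function $h$ with $(\omega+dd^ch)^n=f\,dV$ and $-C_0\le h\le0$, where $C_0$ depends only on $X$, $\omega$ and $C'$. We use it through an auxiliary equation, as in \cite{GL,Dan2}.

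\begin{lem}\label{lem:stab}
There are $c_0,C_0>0$ with the following property. If $0<\e\le1$, $\theta+dd^c\Psi\ge\e\omega$ and $\int_{\{\f<\Psi\}}Y(F)\,dV\le c_0\e^{n+1}$, then $\f\ge\Psi-C_0\e$.
\end{lem}

\begin{proof}
Let $f:=\e^{-n}F\,\mathbf 1_{\{\f<\Psi\}}$. We have $f\le Y(f)\le C_n\e^{-n-1}Y(F)\mathbf 1_{\{\f<\Psi\}}$, so that $\int_XY(f)dV\le|X|/2$ for $c_0$ small. There are thus a constant $b\in[1/2,1]$ and an $\omega$-psh function $h$ with $(\omega+dd^ch)^n=(f+b)dV$ and $-C_0\le h\le0$. The function $\Psi+\e h$ is $\theta$-psh, and on the set $E:=\{\f<\Psi+\e h\}\subset\{\f<\Psi\}$ we have
$$\MA(\Psi+\e h)\ge\e^n(\omega+dd^ch)^n=\MA(\f)+\e^nb\,dV.$$
By \eqref{equ:comp} we get $|E|=0$. Hence $\f\ge\Psi+\e h$ everywhere.
\end{proof}

\subsection{Regularization}
Let $d$ be the distance of $\omega$. For $c,\d>0$ we set
$$\f_t(x):=\sup_{d(x,y)\le t}\f(y),\qquad\f_{c,\d}:=\inf_{0<t<\d}\big(\f_t+c\log(\d/t)\big).$$

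\begin{lem}\label{lem:reg}
There is $C_1>0$ such that, for all small $t$ and $\d$, the following holds.
\begin{itemize}
\item[(i)] $\int_X(\f_t-\f)\,dV\le C_1t^{1/2}$.
\item[(ii)] If $c\ge\d$, there is a quasi-psh function $\Phi$ with $\theta+dd^c\Phi\ge-C_1c\,\omega$ and $\f_{c,\d}-C_1c\le\Phi\le\f_{c,\d}+C_1c$.
\end{itemize}
\end{lem}

\begin{proof}
Take finitely many concentric coordinate balls $B_i''\Subset B_i'\Subset B_i$ such that the $B''_i$ cover $X$. Write $\theta=dd^cg_i$ near $\overline B_i$ with $g_i\le0$, and let $u_i:=\f+g_i$.

(i) If $|y-x|\le t$ and $r=\sqrt t$, then, since $u_i\le0$,
$$u_i(y)\le\cB_{r+t}u_i(y)\le\Big(\frac r{r+t}\Big)^{2n}\cB_ru_i(x)\le\cB_ru_i(x)+2n\sqrt t\,|\cB_ru_i(x)|.$$
We conclude by integrating in $x$, because $\int_{B_i'}(\cB_ru_i-u_i)=O(r^2)$ by Jensen's formula.

(ii) The function $\sup_{|y-x|\le|\tau|}u_i(y)$ is psh in $(x,\tau)$. By Kiselman's minimum principle \cite{Kis},
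$$\Phi_i(x):=\inf_{0<t<\d}\Big(\sup_{|y-x|\le t}u_i(y)+c\log(\d/t)\Big)-g_i(x)$$
is $\theta$-psh on $B_i'$. The Euclidean distance and $d$ are comparable, and dividing $t$ by a constant changes $c\log(\d/t)$ by $O(c)$. As $g_i$ is Lipschitz and $\d\le c$, we get $\f_{c,\d}-Cc\le\Phi_i\le\f_{c,\d}+Cc$. We now glue as in \cite{BK}. Choose smooth functions $-1\le\eta_i\le0$, equal to $0$ on $B_i''$ and to $-1$ near $\partial B_i'$, and set
$$\Phi(x):=\max_{i:\,x\in B_i'}\big(\Phi_i(x)+3Cc\,\eta_i(x)\big).$$
The $i$-th term can be omitted near $\partial B_i'$, so $\Phi$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:modulus}}
Replacing $\chi$ by $\chi+\p_0$ minus a constant, we may assume that $\chi\le0$ and $Z=X\setminus\Omega$. Choose $a>0$ with $2a\,dd^c\chi\ge-\omega$. By \eqref{equ:growth},
\begin{equation}\label{equ:Y}
Y(F)\le C\big(e^{-2\chi}+Y(g)\big),\qquad Y(g)\in L^1(X).
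\end{equation}

\smallskip\noindent{\bf Step 1}. Let $E_t:=\{\f<\p_0+a\chi-t\}$. Since $\p_0\le V_\theta$, we have $e^{-2\chi}\le e^{2(V_\theta-\f)/a}$ on $E_t$, and $|E_t|\to0$ as $t\to\infty$. By Lemma~\ref{lem:exp} and \eqref{equ:Y}, we get $\int_{E_t}Y(F)dV\to0$. Lemma~\ref{lem:stab} with $\e=1$ thus gives $\f\ge\p_0+a\chi-C$. Set
$$\p:=\p_0+2a\chi-C-1,\qquad w:=\f-\p\ge1-a\chi\quad\text{on }\Omega.$$
Then $\theta+dd^c\p\ge2\omega$, and $\p$ and $w$ are locally bounded on $\Omega$. Once $\f$ is known to be continuous on $\Omega$, the function $w$ is lower semicontinuous there. Its sublevel sets are then compact, because each set $\{\chi\ge-t\}$ is a compact subset of $\Omega$.

\smallskip\noindent{\bf Step 2}. Let $\d=e^{-\ell}$ be small and
$$c:=\exp\Big(-\frac{H(\ell/8)}{4n+4}\Big)\ge\d^{1/4}.$$
Fix $B\ge\max\{C_1+1,6/a\}$; we may assume that $Bc\le1/2$. With $\Phi$ as in Lemma~\ref{lem:reg}, put
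$$\Psi:=(1-Bc)\Phi+Bc\,\p-(C_1+1)c,\qquad E:=\{\f<\Psi\}\subset\Omega.$$
We have $\theta+dd^c\Psi\ge c\,\omega$. If $x\in E$, then $\f_{c,\d}(x)-\f(x)>Bc\,w(x)+c$. Taking $t=\d e^{-Bw(x)}$ in the definition of $\f_{c,\d}$, we find that $\f_t(x)-\f(x)>c$. If $-\chi(x)\ge j$, then $t\le\d e^{-6j}$. Lemma~\ref{lem:reg}(i) therefore gives
$$|E\cap\{j\le-\chi<j+1\}|\le C_1c^{-1}\d^{1/2}e^{-3j}\qquad(j\ge0).$$
Summing over $j$ yields $|E|\le\int_Ee^{-2\chi}dV\le C\d^{1/4}$. Next we split $E$ according to whether $g\le\d^{-1/8}$ or not. Since $g\in L_H$,
$$\int_EY(g)\,dV\le C\d^{1/4}Y(\d^{-1/8})+C\sup_{s\ge\ell/8}s^{n+1}e^{-H(s)}\le Ce^{-H(\ell/8)/2}.$$
Thus $\int_EY(F)dV\le Cc^{2n+2}\le c_0c^{n+1}$ for small $\d$. Lemma~\ref{lem:stab} gives $\f\ge\Psi-C_0c$, which implies that $\f_{c,\d}-\f\le Cc\,w$ on $\Omega$.

\smallskip\noindent{\bf Step 3}. Let $K\subset\Omega$ be compact. By Step 2 there is $C_K$ such that for each $x\in K$ some $t<\d$ satisfies
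$$\f_t(x)-\f(x)+c\log(\d/t)\le C_Kc.$$
As $\f_t\ge\f$, this forces $t\ge e^{-C_K}\d$. Hence $\f(y)-\f(x)\le C_Kc$ whenever $x\in K$ and $d(x,y)\le e^{-C_K}\d$. In any coordinate chart, choosing $\d=e^{C_K}d(x,y)$ gives $\ell/8\ge\frac19\log|x-y|^{-1}$ for nearby points. This proves the $H_1$-continuity of $\f$. \qed

\section{Regularity of solutions}

\subsection{Proof of Theorem A}
The gauge $H_1$ of Theorem~\ref{thm:modulus} is divergent because $H$ is. Let $S$ be the closed subset of $\Omega$ formed by the singular sets of the local potentials of $\theta+dd^c\f$, and suppose that $S\neq\emptyset$. With $\p$ as in Theorem~\ref{thm:modulus}, the function $\f-\p$ attains its minimum over $S$ at some point $x$.

Choose coordinates centered at $x$ and write $\theta=dd^cg_0$ near $x$. The function $u:=\f+g_0$ satisfies the assumptions of Theorem B, and $\p':=\p+g_0-\eta|z|^2$ is psh near $x$ for small $\eta>0$. The restriction of $u-\p'=\f-\p+\eta|z|^2$ to $\Sing(u)$ is at least $(u-\p')(x)+\eta|z|^2$. This contradicts Theorem B on a small ball around $x$. Hence $S$ is empty, which is (i). Assertions (ii) and (iii) follow from Theorem~\ref{thm:LLZ} and Schauder theory. \qed

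\subsection{Twisted equations}

\begin{thm}\label{thm:twisted}
Let $\lambda\in\R$, and let $\f$ be a $\theta$-psh function with full Monge-Amp\`ere mass such that $\MA(\f)=e^{\lambda\f}f\,dV$. Assume that $f$ satisfies \eqref{equ:growth} with a divergent gauge, and with $g\in L^p$ for some $p>1$ if $\lambda<0$. Then the conclusions of Theorem A hold with $f$ in place of $F$.
\end{thm}

\begin{proof}
We first check that $F:=e^{\lambda\f}f$ satisfies \eqref{equ:growth}. This is clear if $\lambda\ge0$. If $\lambda<0$, we may assume that $\chi\le0$. We have $e^{\lambda\f}\le k\,e^{\lambda\p_0}$, where $k:=e^{|\lambda|(V_\theta-\f)}$ lies in every $L^q$, $q<\infty$, by Lemma~\ref{lem:exp}. For $N\ge2$, Young's inequality gives
$$F\le C\big(e^{-(2\chi+N|\lambda|\p_0)}+k^2+(kg)^{N/(N-1)}\big).$$
For large $N$ the last two terms lie in $L^{p'}$ for some $p'>1$, and replacing $\chi$ by $2\chi+N|\lambda|\p_0$ does not change $\Omega$.

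By Theorem~\ref{thm:modulus}, $\f$ is continuous on $\Omega$. If $f$ is continuous and positive there, then so is $F$, and Theorem A(i) applies. Now $\f$ is $C^1$, so $F$ is $C^\beta_{\rm loc}$ if $f$ is. We conclude by Theorem A(ii) and Schauder theory.
\end{proof}

\section{Optimality}

In this section $H$ is a convergent gauge and $X=\PP^1\times\PP^1$, with affine coordinates $(\zeta,z)$. We write $\omega=\omega_1+\omega_2$, where $\omega_1=dd^c\log(1+|\zeta|^2)$ and $\omega_2=dd^c\log(1+|z|^2)$. We set
$$x:=\log|\zeta|^2,\qquad y:=\frac{e^x}{1+e^x}\in[0,1],$$
so that $y$ maps $\omega_1$ to Lebesgue measure on $[0,1]$.

\subsection{Outline of the construction}
We add to a constant density a sequence of small bumps, lying very close to the line $\zeta=0$ and accumulating at $(0,1)$. The $k$-th bump forces the potential to vary by a definite amount at a very small distance from this line. A partial Legendre transform shows that this effect propagates almost harmonically in $z$, along a disc on which the previous bump has made the metric degenerate. The disc shrinks at each step, but the total loss is finite because $H$ is convergent.

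\subsection{The density}
For $k\ge1$ set $\ell_k:=3^k$, $p_k:=e^{-\ell_k}$ and $a_k:=\ell_k/L(\ell_k/2)$. By Lemma~\ref{lem:gauge} we have $\sum a_k<\infty$. We can thus choose $\vartheta_k\in[2^{-k},1]$ with $\vartheta_k\to0$ and $\sum a_k\vartheta_k^{-2}<\infty$. Let $d_k:=c(a_k\vartheta_k^{-2}+2^{-k})$, where $c$ is such that $\sum d_k=1$, and put
$$R_k:=1+\sum_{j\ge k}d_j,\qquad w_k:=p_kd_k^2,\qquad K_k:=\frac{\Lambda\ell_k}{\vartheta_kd_k}.$$
The constant $\Lambda\ge1$ will be fixed below. Note that $\ell_k\le K_k=o\big(L(\ell_k/2)\big)$.

Choose smooth functions $\gamma_k\ge0$ on $\PP^1$, supported in the disjoint sets
$$\{R_k-w_k\le|z|\le R_k,\ |\arg z|\le\vartheta_k\},$$
with $\int\gamma_k\,\omega_2=1$ and $\gamma_k\le C/(\vartheta_kw_k)\le e^{C\ell_k}$. Choose also smooth probability densities $\beta_k\le4e^{K_k}$ on $[0,1]$, supported in $[0,e^{-K_k}/2]$. For $1\le J\le\infty$ we define
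$$f_J(y,z):=b_J+\sum_{k\le J}4p_k\big(\beta_k(y)+\beta_k(1-y)\big)\gamma_k(z),\qquad b_J:=1-8\sum_{k\le J}p_k.$$
Then $b_J\in[1/2,1]$ and $\int_Xf_J\,\omega^2=\int_X\omega^2$. The function $f:=f_\infty$ is smooth and positive outside the points $(0,1)$ and $(\infty,1)$.

On the support of the $k$-th term we have $\log f\le CK_k\le L(\ell_k/2)$ for large $k$, hence $e^{H(\log^+f)}\le p_k^{-1/2}$. The integral of $f$ over this support is $O(p_k)$, and $f\le1$ outside all the supports. Therefore $f\in L_H$.

Let $\f_J$ solve $(\omega+dd^c\f_J)^2=f_J\,\omega^2$ with $\sup\f_J=0$. For finite $J$ it is smooth by Yau's theorem \cite{Yau}, and by uniqueness it is an even function of $x$ which does not depend on $\arg\zeta$. These functions are uniformly bounded by Ko\l odziej's theorem. Each of their $L^1$ limit points thus has full mass, and solves the equation with density $f$ by \cite[Corollary 2.21]{BEGZ}. Hence $\f_J\to\f:=\f_\infty$ in $L^1$. The function $\f$ is continuous by Theorem~\ref{thm:modulus}, applied with $\chi=0$.

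\subsection{The partial Legendre transform}
Fix a finite $J$. The function
$$u(x,z):=\log(1+e^x)+\log(1+|z|^2)+\f_J$$
satisfies
$$u_{xx}u_{z\bar z}-|u_{xz}|^2=f_J\,y(1-y)\,\varrho(z),\qquad\varrho(z):=(1+|z|^2)^{-2}.$$
For fixed $z$, the map $x\mapsto u_x$ is an increasing diffeomorphism of $\R$ onto $(0,1)$. Let $p\mapsto\sigma(p,z)$ be its inverse. Since $u_x(0,z)=1/2$, we have $\sigma<0$ for $p<1/2$. Set
$$v(p,z):=u(\sigma,z)-p\sigma,\qquad G(p,z):=\int_0^{e^\sigma/(1+e^\sigma)}f_J(y,z)\,dy.$$
Then $v_p=-\sigma$ and $v_{z\bar z}=u_{z\bar z}-|u_{xz}|^2/u_{xx}=\varrho\,G_p$. The function $v(p,\cdot)-\log(1+|z|^2)$ is smooth on $\PP^1$, so that $\int G_p\,\omega_2=1$. Since $G\to0$ as $p\to0$, we obtain
\begin{equation}\label{equ:toda}
-\sigma_{z\bar z}=\varrho\,G_{pp},\qquad\int_{\PP^1}G(p,\cdot)\,\omega_2=p.
\end{equation}
The first equation is a form of the Toda equation for metrics with a circle symmetry \cite{LeB}.

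\begin{pro}\label{pro:prop}
There are $c_1,C_1>0$, independent of $J$, $k$ and $\Lambda$, with the following property. If $k\le J$ and
\begin{equation}\label{equ:ind}
e^{\sigma(2p_k,z)}\le(p_k/p_1)^2\qquad\text{for }|z|\le R_k,
\end{equation}
then
\begin{equation}\label{equ:deep}
-\sigma(p_k,z)\ge c_1\vartheta_kK_k(R_k-|z|)-C_1\qquad\text{for }|z|\le R_{k+1}.
\end{equation}
\end{pro}

\begin{proof}
Let $\eta$ be a smooth probability density supported in $[p_k,2p_k]$ with $|\eta''|\le Cp_k^{-3}$, and let $W(z):=-\int\sigma(p,z)\eta(p)dp$. By monotonicity,
$$0\le-\sigma(2p_k,z)\le W(z)\le-\sigma(p_k,z).$$
Integrating by parts twice in \eqref{equ:toda} gives $|W_{z\bar z}|\le Cp_k^{-2}G(2p_k,z)$. The supports of the $\gamma_j$ with $j<k$ do not meet $\{|z|\le R_k\}$. On this disc \eqref{equ:ind} thus yields
\begin{equation}\label{equ:lap}
|W_{z\bar z}|\le C+Cp_k^{-2}\sum_{j\ge k}p_j\gamma_j.
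\end{equation}

We next find a circle on which $W$ is large. If $\sigma(2p_k,z)>-K_k$, the interval of integration in $G(2p_k,z)$ contains the support of $\beta_k$, so $G(2p_k,z)\ge4p_k\gamma_k(z)$. By \eqref{equ:toda}, the set of such $z$ has mass at most $1/2$ for $\gamma_k\omega_2$. Hence $W\ge K_k$ on a subset of the annulus $R_k-w_k\le|z|\le R_k$ of area at least $c\vartheta_kw_k$. It follows that for some $R\in[R_k-w_k,R_k]$ we have $W\ge K_k$ on a subset of the circle $|z|=R$ of length at least $c\vartheta_k$.

Now apply Green's formula on the disc of radius $R$, at a point $z$ with $|z|\le R_{k+1}$. Since $w_k\le d_k/2$, the Poisson kernel is at least $c(R-|z|)\ge c(R_k-|z|)/2$. As $W\ge0$, the boundary term is at least $c_1\vartheta_kK_k(R_k-|z|)$. It remains to bound the Green potential of the right-hand side of \eqref{equ:lap}. The Green function satisfies
$$0\le\Gamma(z,z')\le\min\Big\{\log\frac4{|z-z'|},\ C\,\frac{R-|z'|}{|z-z'|^2}\Big\}.$$
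The constant term in \eqref{equ:lap} has bounded potential. On the support of $\gamma_k$ we have $\Gamma(z,\cdot)\le Cw_k/d_k^2=Cp_k$, so the term $j=k$ contributes $O(1)$. For $j>k$, the potential of $\gamma_j$ is at most $C(1+\log\sup\gamma_j)\le C\ell_j$. Since $p_{k+1}=p_k^3$, these terms contribute at most $Cp_k^{-2}\sum_{j>k}p_j\ell_j=O(1)$. This proves \eqref{equ:deep}.
\end{proof}

\subsection{Proof of Theorem C}
Fix $\Lambda\ge1$ with $c_1\Lambda\ge6+C_1$. Condition \eqref{equ:ind} holds for $k=1$, since $2p_1<1/2$. If it holds for some $k\le J$, then \eqref{equ:deep} gives, for $|z|\le R_{k+1}$,
$$-\sigma(2p_{k+1},z)\ge-\sigma(p_k,z)\ge c_1\Lambda\ell_k-C_1\ge6\ell_k=2\ell_{k+1},$$
and \eqref{equ:ind} holds for $k+1$. Thus \eqref{equ:deep} holds for all $k\le J$.

Let $0<\tau<1$ and $X_k:=c_1\Lambda\tau\ell_k/d_k-C_1$. For $J\ge k$ we have shown that $u_x\ge p_k$ on $\{x>-X_k,\ |z|<1-\tau\}$. This inequality passes to the limit $J\to\infty$ in the sense of distributions. Hence, for $|z|<1-\tau$, the continuous function $\f(\cdot,z)+\log(1+|\zeta|^2)$ oscillates by at least $p_k=e^{-\ell_k}$ on the disc $|\zeta|^2\le e^{1-X_k}$. Since $X_k/\ell_k\to\infty$, the function $\f$ is not H\"older continuous near any point of $\{0\}\times\{|z|<1\}$. This proves (i).

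For (ii), note that $H(s)=o(s)$, because $H(s)/s\le\int_s^\infty H(t)t^{-2}dt$. So $s\mapsto12H(9s)$ is again a convergent gauge, and we apply (i) to it. By Theorem~\ref{thm:modulus} the resulting $\f$ is $H$-continuous in every chart. The chart $\C^2$ with coordinates $\zeta$ and $z':=1/(z-1)$ omits the two singular points of $f$ and contains the disc found above. The function
$$\f+\log(1+|\zeta|^2)+\log(|z'|^2+|z'+1|^2)$$
is a potential of $\omega+dd^c\f$ in this chart. It is an exhaustion since $\f$ is bounded, and it has all the required properties. \qed

\section{Singular K\"ahler-Einstein metrics}

\subsection{Proof of Theorem D}
Write $\Delta=\sum a_i\Delta_i$ and $\a=\lambda c_1(K_X+\Delta)$ with $\lambda=\pm1$. Let $s_i$ be a section defining $\Delta_i$, measured with a smooth hermitian metric. By definition, a K\"ahler-Einstein current $\theta+dd^c\f$ satisfies
$$\MA(\f)=e^{\lambda\f}\prod_i|s_i|^{-2a_i}\,dV$$
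for a suitable smooth volume form $dV$. Theorem~\ref{thm:twisted} applies with $\chi=\sum_i\log|s_i|^2$ and $g=0$. \qed

\smallskip

For the existence of such currents, see \cite{BG} for log canonical pairs of general type and \cite{DZ} for the case where $-K_X$ is big.

\subsection{Comparison with previous results}\label{sec:compare}
\mbox{}

\smallskip\noindent{\bf Smoothness.} The proofs in \cite{BEGZ} and \cite{DL} apply Laplacian estimates to smooth approximate solutions on the whole manifold. The proof in \cite{GM} uses Dirichlet problems on an exhaustion of the regular locus, with polynomial control of their data. Each requires global information on the second derivatives of $\log F$. In our argument only the size of $F$ is used globally, through Theorem~\ref{thm:modulus}. For K\"ahler classes and densities which are positive and H\"older continuous on all of $X$, a $C^{2,\beta}$ estimate was proved in \cite{LWZ}.

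\smallskip\noindent{\bf Continuity.} For $L^p$ densities, H\"older continuity on $\Amp(\a)$ is due to \cite{DDGHKZ}. For densities bounded by $e^{-\chi}$, continuity outside the poles was obtained in \cite{DL,Dan1}, and a modulus of continuity in \cite{DDP}. Theorem~\ref{thm:modulus} gives local H\"older continuity in this case.

\smallskip\noindent{\bf Local regularity.} Interior regularity was known for zero boundary values on convex domains \cite{Blo}, under a quadratic lower bound on a large ball \cite{HS}, and for $C^{1,\gamma}$ solutions with $\gamma>1-2/n$ \cite{DHHLSZ}. Pogorelov estimates under a convexity type condition on the Hessian are given in \cite{CHS}. Local solutions with smooth positive density and very poor regularity are constructed in \cite{WW}. The point of Theorem C is that the singularities enter relatively compact sublevel sets, and that this occurs for every convergent gauge.

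\end{document}
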